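\documentclass[english,reqno,11pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=red]{hyperref}

\def\AA{{\mathbb A}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\qd}{\operatorname{qdim}}
\newcommand{\Coeff}{\operatorname{Coeff}}

\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{Qu}{Question}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
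\numberwithin{equation}{subsection}

\begin{document}

\title[Birch's theorem over every global function field]{Birch's theorem for general forms in polynomially many variables over every global function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global function field of characteristic $p$. We prove that a general complete intersection of $R$ forms of degree $d$ in $n\geq 150R^2d^4\log p$ variables over $K$ satisfies weak approximation and the asymptotic formula predicted by Manin's conjecture, with a power saving. There is no condition on the size of the constant field and no relation between $p$ and $d$. In particular, a number of variables polynomial in the degree suffices for general hypersurfaces of all degrees over one fixed global field, for instance $\FF_2(t)$. The word ``general'' refers to an explicit Zariski open condition on the Jordan form of a multiplication operator on a truncated polynomial ring. This Jordan form gives an index which is additive, decreases under degeneration, and bounds exponential sums with constant $1$. It takes the place of Weyl differencing. It also yields a bound of Igusa type for exponential sums and an estimate of Lang-Weil type over the rings $\FF_q[t]/(t^m)$, for all $q$ and $m$.
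\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a global field and let $X\subset\PP_K^{n-1}$ be a smooth hypersurface defined by a form $f$ of degree $d$. When $K=\QQ$, Birch \cite{Birch} showed that the number of integral zeros of $f$ in a large box is governed by the product of the local densities as soon as
\begin{equation}\label{birch}
n>(d-1)2^d.
\end{equation}
Igusa \cite{Igusa} expected a local-global principle already for $n>2d$, and he proposed uniform bounds for exponential sums modulo prime powers as the local part of a proof. Such bounds have been studied in \cite{CN}, and recently by Nguyen \cite{Nguyen}, who relates them to an inductive Lang-Weil estimate for the numbers $\#X(\ZZ/p^m\ZZ)$. The constants in \cite{Nguyen} are uniform once the residue characteristic is large enough. As is pointed out there, such local estimates control the major arcs of the circle method, while the minor arcs remain far out of reach.

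The factor $2^d$ in (\ref{birch}) comes from the minor arcs, because each step of Weyl differencing halves the saving. It is still present in the refinements \cite{BP,DW} over $\QQ$, and in the versions \cite{Lee,BVY,HL1} over function fields of characteristic $p>d$. Polynomial bounds are known for special forms, such as diagonal ones (see \cite{LW} for the field $\FF_q(t)$). Sawin \cite{Sawin} estimated the Weyl sums of diagonal forms over function fields by $\ell$-adic cohomology. Building on this, Hase-Liu \cite{HL2} treated smooth hypersurfaces over $\FF_q(t)$ with a number of variables quadratic in $d$. In the cohomological method a power of $q$ has to beat Betti numbers which grow exponentially with the logarithmic height. Thus $q$ must be large in terms of $d$, and there are also conditions on $p$. So the field has to change with the degree.

In this paper the field is fixed, as it is in Birch's theorem, and the degree is arbitrary. This forces us to work with small $q$ and with $p\leq d$. From now on, $K$ is a global function field of genus $g$ with constant field $\FF_q$ of characteristic $p$. The height of $x\in\PP^{n-1}(K)$ is $H(x)=\prod_v\max_i|x_i|_v$. We denote by $\cS_{n,d,R}$ the affine space over $\FF_p$ of $R$-tuples of forms of degree $d$ in $n$ variables, and by $\log$ the natural logarithm. Our main result is the following.

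\begin{mainthm}\label{A}
Let $p$ be a prime, $d\geq2$, $R\geq1$ and
$$n\geq150R^2d^4\log p.$$
There is a dense Zariski open subset $\cU$ of $\cS_{n,d,R}$ with the following property. Let $K$ be any global function field of characteristic $p$ and let $(f_1,\dots,f_R)\in\cU(K)$. Then these forms define a smooth complete intersection $X\subset\PP_K^{n-1}$, and:
\begin{itemize}
\item $X(K)$ is dense in $\prod_vX(K_v)$;
\item there are $c>0$ and $\delta>0$ such that, as $e\to+\infty$,
$$\#\{x\in X(K)\mid H(x)=q^e\}=c\,q^{(n-Rd)e}\bigl(1+O(q^{-\delta e})\bigr).$$
\end{itemize}
\end{mainthm}

The constant $c$ is the product of local densities (\ref{const}), as in Peyre's formulation of Manin's conjecture \cite{Peyre}. For example, Theorem \ref{A} applies to a general hypersurface of degree $d$ over $\FF_2(t)$ in at least $104d^4$ variables. To our knowledge, no subexponential bound was known for general hypersurfaces of all degrees over any fixed global field. Note that $X(K)\neq\emptyset$ for $n>Rd^2$ by the Tsen-Lang theorem. The content of Theorem \ref{A} is the distribution of the rational points.

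The open set $\cU$ is explicit. Let $\varphi$ be a form of positive degree in $N$ variables over a field $k$ of characteristic $p$. Multiplication by $\varphi$ is a nilpotent operator on $k[x_1,\dots,x_N]/(x_1^p,\dots,x_N^p)$ whose $p^{\textnormal{th}}$ power is zero. Let $a_j$ be its number of Jordan blocks of size $j$. We define the \emph{Jordan index} $\tau(\varphi)\in[0,+\infty]$ by
\begin{equation}\label{deftau}
p^{N-\tau(\varphi)}=\sum_{j=1}^pa_j\frac{\sin(j\pi/p)}{\sin(\pi/p)}.
\end{equation}
For $p=2$, the right-hand side is the dimension of the kernel of $\varphi$ modulo its image. The \emph{polar index} of a form $f$ in $n$ variables is
$$\rho(f):=\tau(f^\sharp),\qquad\textnormal{where}\quad f^\sharp(x,y):=\sum_{i=1}^ny_i\frac{\partial f}{\partial x_i}(x).$$
It plays the role of the codimension of the singular locus in Birch's theorem, as the next statement shows. We write $\cO_v$ for the ring of integers of the completion $K_v$ and $q_v$ for the size of its residue field. The Haar measure on $K_v^n$ gives volume $1$ to $\cO_v^n$.

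\begin{mainthm}\label{B}
Let $\mathbf f=(f_1,\dots,f_R)$ be forms of degree $d\geq2$ in $n$ variables over $K$. Suppose that there is a real number
$$\rho_0>2R(R+1)d(d+1)$$
such that $\rho(\sum_j\lambda_jf_j)\geq\rho_0$ for all $\lambda\in K^R\setminus\{0\}$, and set $\eta=\frac{\rho_0}{2Rd(d+1)}-R-1>0$. Let $\Omega=\prod_v\Omega_v$, where $\Omega_v\subset K_v^n$ is compact and open, and equal to $\cO_v^n$ for almost all $v$. Then the limits
$$\sigma_v=\lim_{m\to+\infty}q_v^{Rm}\vol\{x\in\Omega_v\mid\ord_vf_j(x)\geq m\textnormal{ for all }j\}$$
exist and $\sum_v|\sigma_v-1|<+\infty$. For all ideles $\xi$ of $K$ of norm $|\xi|=q^e$ with $e$ large enough, we have
$$\#\{x\in K^n\cap\xi\Omega\mid\mathbf f(x)=0\}=q^{(n-R)(1-g)}q^{(n-Rd)e}\Bigl(\prod_v\sigma_v+O(q^{-\eta e/2})\Bigr),$$
where the implied constant does not depend on $\xi$. If each $\Omega_v$ contains a non-singular zero of $\mathbf f$, then $\prod_v\sigma_v>0$.
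\end{mainthm}

To apply Theorem \ref{B}, we need a lower bound of the polar index.

\begin{mainthm}\label{C}
Let $d\geq2$ and $R\geq1$. There is a dense Zariski open subset $\cU'$ of $\cS_{n,d,R}$ such that
$$\rho\Bigl(\sum_{j=1}^R\lambda_jf_j\Bigr)\geq\frac{n-6Rd^2}{24d^2\log p}$$
for all fields $k$ of characteristic $p$, all $(f_1,\dots,f_R)\in\cU'(k)$ and all $\lambda\in k^R\setminus\{0\}$.
\end{mainthm}

The polar index also bounds the exponential sums studied in \cite{Igusa,CN,Nguyen}, over all local fields of positive characteristic.

\begin{mainthm}\label{D}
Let $\cO=\FF_q[[\varpi]]$ and let $F\in\cO[x_1,\dots,x_n]$ have degree at most $d$, with $d\geq2$. Let $f$ be the reduction modulo $\varpi$ of the homogeneous part of degree $d$ of $F$. Let $m\geq1$ and let $\Psi$ be an additive character of $\cO$ which is trivial on $\varpi^m\cO$ but not on $\varpi^{m-1}\cO$. Then
$$\Bigl|\int_{\cO^n}\Psi(F(x))|dx|\Bigr|\leq q^{-\frac12\rho(f)\lceil m/d\rceil}.$$
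\end{mainthm}

\begin{cor}\label{corLW}
With the notation of Theorem \ref{D}, let $Y\subset\AA_\cO^n$ be defined by $F$. For all $m\geq2$, we have
$$\bigl|\#Y(\cO/\varpi^m)-q^{n-1}\#Y(\cO/\varpi^{m-1})\bigr|\leq q^{mn-\frac12\rho(f)\lceil m/d\rceil}.$$
\end{cor}

This has the shape of the estimate in \cite[Theorem A]{Nguyen}. For general $f$ and $n\geq12d^2$, the rate of decay in $m$ is at least $n/(96d^3\log p)$. This is weaker than the rate $n/d$ expected in large characteristic \cite{CN}, but the constant is $1$ and no residue field is excluded.

Let us describe the method and its sources. We bound an exponential sum over $\FF_p^N$ by comparing multiplication by a polynomial on the ring of functions with multiplication by its leading form on the associated graded ring. Dimension arguments of this kind go back to Smolensky \cite{Smo}. The insight that they can be made multiplicative over blocks of variables, and then give bounds of size $\exp(-cN/d^2)$, is due to Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHLLTV} (see also \cite{More}). We use it in a form adapted to algebraic geometry. The right-hand side of (\ref{deftau}) is the classical quantum dimension on the representation ring of \cite{HM}. It is multiplicative and semicontinuous, so it is monotone under degeneration, like the functionals in Strassen's theory of tensors \cite{Strassen}.

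The main step is Proposition \ref{minor}. For a frequency of degree $\ell$, it shows that $2(d+1)$ copies of the leading form of the Weyl sum degenerate to about $\ell/(Rd)$ independent polar forms of the system. The factor $2(d+1)$ replaces the factor $2^{d-1}$ lost in Weyl differencing. Our set-up of the circle method is the one in \cite{HL1,Sawin}, and the multiplication pairing attached to a frequency is also central in \cite{HL2}. Theorem \ref{C} follows from an argument of Flanders \cite{Flanders} and a theorem of Sperner type \cite{BTK}.

We do not reach Igusa's bound $n>2d$, and we prove nothing over number fields. Moreover, for $p\leq d$ the hypothesis of Theorem \ref{B} does not follow from smoothness (see Example \ref{fermat}), so Theorem \ref{A} does not cover every smooth form.

\section{Preliminaries}

In this section we fix the notation for function fields and establish the properties of the Jordan index.

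\subsection{Global function fields}
Let $\AA_K$ be the ring of adeles of $K$. For a divisor $D=\sum_vD_vv$, we set
$$\AA(D)=\{a\in\AA_K\mid\ord_v(a_v)\geq-D_v\textnormal{ for all }v\},\qquad\cL(D)=K\cap\AA(D).$$
By the Riemann-Roch theorem, if $\deg D\geq2g-1$ then
\begin{equation}\label{RR}
\dim_{\FF_q}\cL(D)=\deg D+1-g\qquad\textnormal{and}\qquad\AA_K=K+\AA(D).
\end{equation}
There are $h_K$ divisor classes of each degree, where $h_K$ is the class number, and there are $O(q^\ell)$ effective divisors of degree $\ell$. We set $\zeta_K(s)=\sum_{Z\geq0}q^{-s\deg Z}$. We fix a non-trivial additive character $\psi$ of $\FF_q$.

We also fix $t\in K\setminus\FF_q$. Let $P$ be its divisor of poles, and set $\gamma=\deg P$ and $a_0=2g+1$.

\begin{lem}\label{span}
Let $d\geq2$ and let $a\geq da_0$ be a multiple of $d$. Set $u_i=t^{ia/d}\in\cL(aP)$ for $0\leq i\leq d$. Then
$$\cL(daP)=\sum_{i=0}^du_i^{d-1}\cL(aP).$$
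\end{lem}
\begin{proof}
Let $P_0$ be the divisor of zeros of $t$ and let $j\geq a_0$. The subspaces $\cL(jP)$ and $t\cL(jP)=\cL((j+1)P-P_0)$ of $\cL((j+1)P)$ intersect in $\cL(jP-P_0)$. By (\ref{RR}), their sum is $\cL((j+1)P)$. It follows by induction that $\cL(bP)=\sum_{j=0}^{b-a_0}t^j\cL(a_0P)$ for all $b\geq a_0$. So the right-hand side in the lemma is the sum of the spaces $t^j\cL(a_0P)$ for $j$ in the union of the intervals
$$[\,i(a-a/d),\ i(a-a/d)+a-a_0\,],\qquad0\leq i\leq d.$$
Since $a/d\geq a_0$, this union is $[0,da-a_0]$.
\end{proof}

\subsection{Nilpotent operators}
Let $k$ be a field of characteristic $p$. We consider finite-dimensional $k$-vector spaces $M$ with an operator $T$ such that $T^p=0$. On a tensor product we use the operator $T\otimes1+1\otimes T$. Each $M$ is a direct sum of Jordan blocks $J_j=k[T]/(T^j)$ with $1\leq j\leq p$, and we put $J_0=0$. We set
$$[j]=\frac{\sin(j\pi/p)}{\sin(\pi/p)},\qquad\qd\Bigl(\bigoplus_jJ_j^{\oplus a_j}\Bigr)=\sum_ja_j[j].$$
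Then $[0]=[p]=0$, $0\leq[j]\leq j$ for $0\leq j\leq p$, and $[2][j]=[j-1]+[j+1]$.

\begin{lem}\label{qdim}
We have $\qd(M\otimes M')=\qd(M)\qd(M')$ and
\begin{equation}\label{ranks}
\qd(M)=\dim M-4\sin^2\Bigl(\frac{\pi}{2p}\Bigr)\sum_{i=1}^{p-1}[i]\rk(T^i).
\end{equation}
\end{lem}
\begin{proof}
Let $1\leq j<p$. In $J_2\otimes J_j=k[X,Y]/(X^2,Y^j)$, we have $(X+Y)^j=jXY^{j-1}\neq0$ and $(X+Y)^{j+1}=0$. The cokernel of $X+Y$ has dimension at most $2$, so there are at most two blocks. Hence $J_2\otimes J_j\cong J_{j-1}\oplus J_{j+1}$. Moreover, $J_2\otimes J_p=k[X,Y]/(X^2,(X+Y)^p)\cong J_p^{\oplus2}$. Therefore $\qd(J_2\otimes M)=[2]\qd(M)$ for all $M$. Applying this to $J_j\otimes M$ gives
$$\qd(J_{j+1}\otimes M)=[2]\qd(J_j\otimes M)-\qd(J_{j-1}\otimes M)$$
for $1\leq j<p$. By induction, $\qd(J_j\otimes M)=[j]\qd(M)$ for $j\leq p$. This is the first assertion.

It suffices to prove (\ref{ranks}) for $M=J_j$. Since $[0]=0$ and $[1]=1$, summation by parts gives
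$$j-[j]=\sum_{i=1}^{j-1}(j-i)\bigl(2[i]-[i-1]-[i+1]\bigr).$$
Here $j-i=\rk(T^i)$ and $2[i]-[i-1]-[i+1]=(2-[2])[i]=4\sin^2(\frac{\pi}{2p})[i]$.
\end{proof}

\subsection{The Jordan index}
Let $A_N=k[x_1,\dots,x_N]/(x_1^p,\dots,x_N^p)$, and let $\varphi$ be a form of degree $d\geq1$ in $N$ variables over $k$. We allow $\varphi=0$. We write $\rk(\varphi^i)$ for the rank of multiplication by $\varphi^i$ on $A_N$. By (\ref{deftau}), we have $p^{N-\tau(\varphi)}=\qd(A_N)$, where $T$ acts by $\varphi$. In particular, $\tau(0)=0$.

The ideal $(x_1^p,\dots,x_N^p)$ is stable under linear changes of variables. Thus $\tau(\varphi)$ makes sense for a form on any finite-dimensional vector space. It is unchanged if we multiply $\varphi$ by a non-zero scalar or apply a field homomorphism to its coefficients.

\begin{lem}\label{tau}
The Jordan index of forms of degree $d$ has the following properties.
\begin{itemize}
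\item[(i)] If $x$ and $y$ are disjoint sets of variables, then $\tau(\varphi_1(x)+\varphi_2(y))=\tau(\varphi_1)+\tau(\varphi_2)$.
\item[(ii)] Let $(\varphi_s)_{s\in S}$ be a form with coefficients in the ring of functions of an $\FF_p$-scheme $S$. For each real number $r$, the set $\{s\mid\tau(\varphi_s)\geq r\}$ is open in $S$. In particular, $\tau$ does not increase under specialization.
\item[(iii)] For each linear map $L$, we have $\tau(\varphi\circ L)\leq\tau(\varphi)$.
\item[(iv)] For forms on the same space, we have $\tau(\varphi_1+\varphi_2)\leq\tau(\varphi_1)+\tau(\varphi_2)$.
\item[(v)] We have $\tau(\varphi^\sharp)\leq2\tau(\varphi)$.
\end{itemize}
\end{lem}
\begin{proof}
Item (i) is the first assertion of Lemma \ref{qdim}. Item (ii) follows from (\ref{ranks}), because each $s\in S$ has a neighbourhood on which none of the ranks is smaller than at $s$.

For (iii), we choose coordinates in which $L(x',z)=(x',0)$. By (i), the unused variables $z$ and $x''$ do not affect the index of $\varphi(x',0)$. This form is the specialization at $\epsilon=0$ of $\varphi(x',\epsilon x'')$, which is equivalent to $\varphi$ over $k(\epsilon)$. So (iii) follows from (ii). Item (iv) follows from (i) and (iii) by restricting to the diagonal.

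Finally, $\epsilon^{-1}(\varphi(x+\epsilon y)-\varphi(x))$ has coefficients in $k[\epsilon]$ and specializes to $\varphi^\sharp$ at $\epsilon=0$. By (iii) and (iv), its index over $k(\epsilon)$ is at most $2\tau(\varphi)$. This proves (v).
\end{proof}

Note that (i), (ii) and (iii) also hold for $\rho$ in place of $\tau$. For (iii), this is because $(f\circ L)^\sharp(x,y)=f^\sharp(Lx,Ly)$.

\subsection{Exponential sums over finite fields}

\begin{prop}\label{sum}
Let $G\in\FF_q[x_1,\dots,x_N]$ have degree at most $d$, and let $\varphi$ be its homogeneous part of degree $d$. Then
$$\Bigl|q^{-N}\sum_{x\in\FF_q^N}\psi(G(x))\Bigr|\leq q^{-\tau(\varphi)}.$$
\end{prop}
\begin{proof}
Suppose first that $q=p$. The ring of functions $\FF_p^N\to\FF_p$ is $\FF_p[x]/(x_1^p-x_1,\dots,x_N^p-x_N)$. It is filtered by degree, with associated graded ring $A_N$. Let $I\subset\FF_p$ have $i$ elements. Multiplication by $\prod_{c\in I}(G-c)$ raises the filtration by at most $di$ and induces multiplication by $\varphi^i$ on $A_N$. The associated graded space of its kernel is therefore contained in the kernel of $\varphi^i$. The kernel of multiplication by a function has dimension equal to the number of zeros of that function. Thus, with the notation of (\ref{deftau}),
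\begin{equation}\label{major}
\#G^{-1}(I)\leq\kappa_i:=\dim\ker(\varphi^i)=\sum_ja_j\min(i,j).
\end{equation}

Choose a complex number $z$ with $|z|=1$ such that $z\sum_x\psi(G(x))$ is real and non-negative. We enumerate $\FF_p=\{c_1,\dots,c_p\}$ so that the numbers $w_i=\Re(z\psi(c_i))$ are non-increasing. The $j$ roots of unity of order dividing $p$ which are closest to $\bar z$ can be taken consecutive, and their sum has absolute value $[j]$. So $w_1+\dots+w_j\leq[j]$. Let $N_i=\#G^{-1}(c_i)$. By (\ref{major}), we have $N_1+\dots+N_i\leq\kappa_i$, with equality for $i=p$. Summation by parts gives
$$\Bigl|\sum_x\psi(G(x))\Bigr|=\sum_{i=1}^pN_iw_i\leq\sum_{i=1}^p(\kappa_i-\kappa_{i-1})w_i=\sum_ja_j(w_1+\dots+w_j)\leq p^{N-\tau(\varphi)}.$$

Now let $q=p^s$. We write $\psi=\psi_0(\operatorname{Tr}_{\FF_q/\FF_p}(c\,\cdot))$, with $c\in\FF_q^\times$ and $\psi_0$ a non-trivial character of $\FF_p$. Let $\omega_1,\dots,\omega_s$ be a basis of $\FF_q$ over $\FF_p$. Our sum is the sum of $\psi_0(\tilde G)$ over $(\FF_p^N)^s$, where
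$$\tilde G(y_1,\dots,y_s)=\sum_{\sigma\in\operatorname{Gal}(\FF_q/\FF_p)}\sigma(c)\,G^\sigma\Bigl(\sum_i\sigma(\omega_i)y_i\Bigr)$$
has coefficients in $\FF_p$. The matrix $(\sigma(\omega_i))$ is invertible. So the part of degree $d$ of $\tilde G$ is equivalent over $\FF_q$ to the sum of the forms $\sigma(c)\varphi^\sigma$ in disjoint variables. Its index is $s\tau(\varphi)$ by Lemma \ref{tau}(i), and the first case applies.
\end{proof}

\section{Estimate of Lang-Weil type over finite rings}\label{local}

In this section we prove Theorem \ref{D}. The proof shows the degeneration argument in its simplest form.

\begin{proof}[Proof of Theorem \ref{D}]
We have $\Psi=\psi\circ\alpha$ for an $\FF_q$-linear map $\alpha:\cO/\varpi^m\to\FF_q$ with $\alpha(\varpi^{m-1})\neq0$. We write $x=\sum_{j=0}^{m-1}x^{(j)}\varpi^j$ with $x^{(j)}\in\FF_q^n$. Then $\alpha(F(x))$ is a polynomial of degree at most $d$ in the $x^{(j)}$. Let $\varphi$ be its part of degree $d$. By Proposition \ref{sum}, it suffices to show that $2\tau(\varphi)\geq k\rho(f)$, where $k=\lceil m/d\rceil$. We may work over $\overline{\FF}_q$.

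We give weight $j$ to the variables $x^{(j)}$. Every monomial of $\varphi$ has weight at most $m-1$, and the part of weight $m-1$ is $\alpha(\varpi^{m-1})\varphi_0$, where
$$\varphi_0(x)=\Coeff_{\varpi^{m-1}}f(x).$$
This part is the value at $\epsilon=0$ of $\epsilon^{m-1}\varphi((\epsilon^{-j}x^{(j)})_j)$. By Lemma \ref{tau}(ii) and (v), we have $2\tau(\varphi)\geq2\tau(\varphi_0)\geq\tau(\varphi_0^\sharp)$.

Let $c_1,\dots,c_k\in\overline{\FF}_q$ be distinct. The pairing $(w,h)\mapsto\Coeff_{\varpi^{m-1}}(wh)$ on polynomials in $\varpi$ of degree less than $m$ is perfect. So there is $w$ such that $\Coeff_{\varpi^{m-1}}(wh)=\sum_ih(c_i)$ for all such $h$. Let $x,y$ be vectors of polynomials in $\varpi$ of degree less than $k$. Then $f^\sharp(x,y)$ has degree at most $d(k-1)<m$. Since $f^\sharp$ is linear in $y$, we obtain
$$\varphi_0^\sharp(x,\,wy\bmod\varpi^m)=\Coeff_{\varpi^{m-1}}\bigl(wf^\sharp(x,y)\bigr)=\sum_{i=1}^kf^\sharp(x(c_i),y(c_i)).$$
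The values $x(c_i),y(c_i)$ are independent linear coordinates on the space of pairs $(x,y)$. By Lemma \ref{tau}(i) and (iii), we have $\tau(\varphi_0^\sharp)\geq k\rho(f)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corLW}]
By orthogonality, $\#Y(\cO/\varpi^m)=q^{m(n-1)}\sum_\Psi\int_{\cO^n}\Psi(F(x))|dx|$, where $\Psi$ runs over the characters of $\cO/\varpi^m$. The characters which are trivial on $\varpi^{m-1}\cO$ contribute $q^{n-1}\#Y(\cO/\varpi^{m-1})$. There are fewer than $q^m$ other characters, and Theorem \ref{D} applies to each of them.
\end{proof}

\section{The asymptotic formula for forms of large polar index}\label{global}

In this section we prove Theorem \ref{B}, and we keep its notation and assumptions. Implied constants may depend on $K,\mathbf f,\Omega,\rho_0$ and $t$. They do not depend on the idele $\xi$ or on the frequency $\alpha$ introduced below. We always suppose that $e$ is large enough.

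\subsection{Setting up the circle method}
The set $\Omega$ is a finite disjoint union of cosets $b+\AA(D_0)^n$ for a suitable divisor $D_0$. Both the counting function and $\prod_v\sigma_v$ are additive for this decomposition, which changes only finitely many factors. Thus, to prove the convergence and the asymptotic formula, we may suppose that $\Omega=b+\AA(D_0)^n$.

We choose a divisor $D_1\geq D_0$ with $b\in\AA(D_1)^n$, and a divisor $B$ such that all coefficients of the $f_j$ lie in $\cL(B)$. The divisor $\Xi=-\sum_v\ord_v(\xi_v)v$ has degree $e$. We set
$$E_0=dD_1+B,\qquad D=D_0+\Xi,\qquad E=E_0+d\Xi.$$
Then
\begin{equation}\label{degs}
dD+B\leq E,\qquad\deg D=e+O(1),\qquad\deg E=d\deg D+O(1).
\end{equation}
By (\ref{RR}), we have $K^n\cap\xi\Omega=x_0+\cL(D)^n$ for some $x_0\in\cL(D_1+\Xi)^n$. Each $f_j$ maps this set to $\cL(E)$.

A \emph{frequency} is an element $\alpha=(\alpha_1,\dots,\alpha_R)$ of $\TT=\operatorname{Hom}_{\FF_q}(\cL(E),\FF_q)^R$. We set
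$$S(\alpha)=\frac1{\#\cL(D)^n}\sum_{x\in\cL(D)^n}\psi\Bigl(\sum_{j=1}^R\alpha_j\bigl(f_j(x_0+x)\bigr)\Bigr).$$
By orthogonality and (\ref{RR}), we have
\begin{equation}\label{circle}
\#\{x\in K^n\cap\xi\Omega\mid\mathbf f(x)=0\}=q^{(n-R)(1-g)+(n-Rd)e}\,q^{n\deg D_0-R\deg E_0}\sum_{\alpha\in\TT}S(\alpha).
\end{equation}

We say that $\alpha$ is \emph{supported on} an effective divisor $Z$ if every $\alpha_j$ vanishes on $\cL(E-Z)$. The least degree of such a $Z$ is denoted by $\deg\alpha$. Taking for $Z$ a multiple of $P$ shows that $\deg\alpha\leq\deg E+\gamma$. At most $q^{R\deg Z}$ frequencies are supported on $Z$, so
\begin{equation}\label{count}
\#\{\alpha\in\TT\mid\deg\alpha=\ell\}=O(q^{(R+1)\ell}).
\end{equation}

\subsection{The minor arcs}

\begin{lem}\label{relations}
Let $\alpha\in\TT$ and let $M$ be a divisor with $R\deg M<\deg\alpha$. Set
$$\cR=\Bigl\{h\in\cL(M)^R\ \Big|\ \sum_j\alpha_j(wh_j)=0\textnormal{ for all }w\in\cL(E-M)\Bigr\}.$$
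Then there is $\lambda\in K^R\setminus\{0\}$ such that $\sum_j\lambda_jh_j=0$ for all $h\in\cR$.
\end{lem}
\begin{proof}
Otherwise, there is an $R\times R$ matrix $(h_{ij})$ whose rows lie in $\cR$ and whose determinant $\Delta\in\cL(RM)$ is non-zero. The entries $c_{li}$ of its adjugate lie in $\cL((R-1)M)$, and $\sum_ic_{li}h_{ij}=\delta_{lj}\Delta$. The divisor $Z=\operatorname{div}(\Delta)+RM$ is effective of degree $R\deg M$, and $\cL(E-Z)=\Delta\cL(E-RM)$. For $w\in\cL(E-RM)$, we have $c_{li}w\in\cL(E-M)$. Therefore
$$\alpha_l(\Delta w)=\sum_i\sum_j\alpha_j(c_{li}wh_{ij})=0$$
for all $l$. So $\alpha$ is supported on $Z$, which contradicts $\deg Z<\deg\alpha$.
\end{proof}

\begin{prop}\label{minor}
For all $\alpha\in\TT$, we have
$$|S(\alpha)|=O\bigl(q^{-\frac{\rho_0}{2Rd(d+1)}\deg\alpha}\bigr)=O\bigl(q^{-(R+1+\eta)\deg\alpha}\bigr).$$
\end{prop}
\begin{proof}
Let $\ell=\deg\alpha$. In linear coordinates on $\cL(D)^n$, the phase of $S(\alpha)$ is a polynomial of degree at most $d$ over $\FF_q$. Its part of degree $d$ is
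$$\varphi(x)=\sum_j\alpha_j(f_j(x)),\qquad\textnormal{and}\qquad\varphi^\sharp(x,y)=\sum_j\alpha_j(f_j^\sharp(x,y)).$$
By Proposition \ref{sum}, it suffices to prove that
\begin{equation}\label{goal}
2(d+1)\tau(\varphi)\geq\rho_0\frac{\ell}{Rd}-O(1).
\end{equation}

\emph{Step 1: choice of a smaller space of variables.} Let $a$ be the least multiple of $d$ such that $a\geq da_0$ and $R\deg(E-daP)<\ell$. We set
$$D'=D-aP,\qquad M=E-daP,\qquad k=\dim\cL(D').$$
By (\ref{degs}), we have $dD'+B\leq M$ and $\deg M=d\deg D'+O(1)$. If $a>da_0$, then the minimality of $a$ gives $\deg M\geq\ell/R-d^2\gamma$. If $a=da_0$, then $\deg M=\deg E-O(1)\geq\ell-O(1)$. In both cases,
\begin{equation}\label{k}
k\geq\deg D'+1-g\geq\frac{\ell}{Rd}-O(1).
\end{equation}

In the rest of the proof we extend scalars to $\overline{\FF}_q$, which does not change Jordan indexes. We write $\overline\cL(\cdot)=\cL(\cdot)\otimes\overline{\FF}_q$, and we view its elements as rational functions on the smooth projective curve $\overline C$ over $\overline{\FF}_q$ attached to $K$.

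\emph{Step 2: arbitrary multipliers.} Let $w\in\overline\cL(daP)=\overline\cL(E-M)$. We consider the form
$$\varphi_w(x,y)=\sum_j\alpha_j\bigl(wf_j^\sharp(x,y)\bigr),\qquad x,y\in\overline\cL(D')^n.$$
It is well defined, since $f_j^\sharp(x,y)\in\overline\cL(dD'+B)\subset\overline\cL(M)$. By Lemma \ref{span}, we can write $w=\sum_{i=0}^du_i^{d-1}v_i$ with $u_i,v_i\in\overline\cL(aP)$. The forms $f_j^\sharp$ have bidegree $(d-1,1)$, and $u_ix,v_iy\in\overline\cL(D)^n$. Hence
$$\varphi_w(x,y)=\sum_{i=0}^d\varphi^\sharp(u_ix,v_iy).$$
By Lemma \ref{tau}(iii), (iv) and (v), we obtain
\begin{equation}\label{upper}
\tau(\varphi_w)\leq(d+1)\tau(\varphi^\sharp)\leq2(d+1)\tau(\varphi).
\end{equation}

\emph{Step 3: a multiplier which separates the variables.} Let $\cR$ and $\lambda$ be as in Lemma \ref{relations}, and set $f=\sum_j\lambda_jf_j$. By assumption, $\rho(f)\geq\rho_0$. For $Q\in\overline C(\overline{\FF}_q)$, let $f_Q$ be obtained by evaluating the coefficients of $f$ at $Q$. For all but finitely many $Q$, the $\lambda_j$, the coefficients of the $f_j$, and the elements of $\overline\cL(M)$ and $\overline\cL(D')$ are regular at $Q$, and $\rho(f_Q)\geq\rho_0$ by Lemma \ref{tau}(ii). A non-zero function has only finitely many zeros. So we can choose such points $Q_1,\dots,Q_k$ for which the evaluation map $\overline\cL(D')\to\overline{\FF}_q^{\,k}$ is an isomorphism.

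The linear functional
$$h\mapsto\sum_{i=1}^k\sum_{j=1}^R\lambda_j(Q_i)h_j(Q_i)$$
on $\overline\cL(M)^R$ vanishes on $\cR\otimes\overline{\FF}_q$. This subspace is the kernel on the right of the pairing $(w,h)\mapsto\sum_j\alpha_j(wh_j)$. Therefore the functional equals $h\mapsto\sum_j\alpha_j(wh_j)$ for some $w\in\overline\cL(E-M)$. For this $w$, we have
$$\varphi_w(x,y)=\sum_{i=1}^kf_{Q_i}^\sharp\bigl(x(Q_i),y(Q_i)\bigr).$$
By the choice of the $Q_i$, the summands involve disjoint sets of variables. Thus $\tau(\varphi_w)\geq k\rho_0$ by Lemma \ref{tau}(i). Together with (\ref{k}) and (\ref{upper}), this gives (\ref{goal}).
\end{proof}

By Proposition \ref{minor} and (\ref{count}), we have
\begin{equation}\label{tail}
\sum_{\deg\alpha>e/2}|S(\alpha)|=O(q^{-\eta e/2}).
\end{equation}

\subsection{The major arcs}
For a place $v$ and an integer $m\geq0$, we set
$$\mu_v(m)=\frac{q_v^{Rm}}{\vol(\Omega_v)}\vol\{x\in\Omega_v\mid\ord_vf_j(x)\geq m-E_{0,v}\textnormal{ for all }j\}.$$
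Then $\mu_v(0)=1$, and we put $\mu_v(-1)=0$. For an effective divisor $Z$, we set
$$\nu(Z)=\prod_v\bigl(\mu_v(Z_v)-\mu_v(Z_v-1)\bigr).$$
These numbers do not depend on $\xi$.

\begin{lem}\label{majorarcs}
For each $\alpha\in\TT$ with $\deg\alpha\leq e/2$, there is a unique effective divisor $Z(\alpha)$ of degree $\deg\alpha$ on which $\alpha$ is supported. For each effective divisor $Z$ of degree at most $e/2$, we have
$$\sum_{Z(\alpha)=Z}S(\alpha)=\nu(Z).$$
\end{lem}
\begin{proof}
Let $Z_1,Z_2$ be effective divisors of degree at most $e/2$. Since $d\geq2$ and $e$ is large, we have $\deg(E-\max(Z_1,Z_2))\geq2g-1$. Counting dimensions with (\ref{RR}) gives
$$\cL(E-Z_1)+\cL(E-Z_2)=\cL(E-\min(Z_1,Z_2)).$$
So a frequency supported on both $Z_1$ and $Z_2$ is supported on $\min(Z_1,Z_2)$. This proves the first assertion. It also shows that, for $\deg Z\leq e/2$, the frequencies supported on $Z$ are exactly those with $Z(\alpha)\leq Z$.

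Fix such a $Z$. By (\ref{RR}), there are exactly $q^{R\deg Z}$ of these frequencies. By orthogonality, $\sum_{Z(\alpha)\leq Z}S(\alpha)$ is $q^{R\deg Z}$ times the proportion of $x\in x_0+\cL(D)^n$ with $\mathbf f(x)\in\AA(E-Z)^R$. For $x\in\xi\Omega\subset\AA(D_1+\Xi)^n$, this condition depends only on $x$ modulo $\AA(D-Z)^n$. Since $\deg(D-Z)\geq2g-1$, the map $\cL(D)\to\AA(D)/\AA(D-Z)$ is surjective. So the proportion can be computed on $\xi\Omega$ with the Haar measure. By homogeneity, it equals the proportion of $x\in\Omega$ with $\mathbf f(x)\in\AA(E_0-Z)^R$. Hence
$$\sum_{Z(\alpha)\leq Z}S(\alpha)=\prod_v\mu_v(Z_v),$$
and the second assertion follows by M\"obius inversion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $Z$ be any effective divisor. We apply Lemma \ref{majorarcs} with an idele $\xi$ for which $e\geq2\deg Z$. The constant in Proposition \ref{minor} does not depend on $\xi$, so
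$$\nu(Z)=O(q^{-(1+\eta)\deg Z}).$$
Therefore $\sum_Z\nu(Z)$ converges absolutely, and the terms with $\deg Z>e/2$ contribute $O(q^{-\eta e/2})$. In particular, the limit $\mu_v=\lim_m\mu_v(m)=\sum_{m\geq0}\nu(mv)$ exists, we have $\sum_v|\mu_v-1|<+\infty$, and $\sum_Z\nu(Z)=\prod_v\mu_v$. By Lemma \ref{majorarcs} and (\ref{tail}),
$$\sum_{\alpha\in\TT}S(\alpha)=\prod_v\mu_v+O(q^{-\eta e/2}).$$
Since $\vol(\Omega_v)=q_v^{nD_{0,v}}$, we have $\sigma_v=q_v^{nD_{0,v}-RE_{0,v}}\mu_v$. So the convergence and the asymptotic formula follow from (\ref{circle}).

Finally, let $\Omega$ be arbitrary again. If $\Omega_v$ contains a non-singular zero of $\mathbf f$, then $f_1,\dots,f_R$ are part of a system of analytic coordinates near this zero, and hence $\sigma_v>0$. If this holds for all $v$, then the absolutely convergent product $\prod_v\sigma_v$ is positive.
\end{proof}

\section{Lower bound of the polar index}\label{lower}

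In this section we prove Theorem \ref{C} and deduce Theorem \ref{A}.

\subsection{Multiplication by a general form}
We work over $k=\overline{\FF}_p$. Let $\mathfrak m$ be the maximal ideal of $A_m$. Let $W_m$ be the largest size of an antichain, for divisibility, among the monomials in $m$ variables with all exponents less than $p$.

\begin{lem}\label{width}
If $m\geq4$, then $W_m\leq2p^{m-1}/\sqrt m$.
\end{lem}
\begin{proof}
By the theorem of de Bruijn, van Ebbenhorst Tengbergen and Kruyswijk \cite{BTK}, $W_m$ is the largest coefficient of $(1+T+\dots+T^{p-1})^m$. Thus
$$W_m\leq p^m\int_{-1/2}^{1/2}|\phi(s)|^mds,\qquad\textnormal{where}\quad\phi(s)=\frac{\sin(p\pi s)}{p\sin(\pi s)}=\prod_{j\geq1,\ p\nmid j}\Bigl(1-\frac{p^2s^2}{j^2}\Bigr).$$
If $|s|\leq1/p$, the product shows that $0\leq\phi(s)\leq1-p^2s^2\leq\exp(-p^2s^2)$. If $1/p\leq|s|\leq1/2$, then $|\phi(s)|\leq1/(2p|s|)$. So the integral is at most
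$$\frac{\sqrt\pi}{p\sqrt m}+\frac{2^{1-m}}{p(m-1)}\leq\frac{2}{p\sqrt m}.\qedhere$$
\end{proof}

\begin{lem}\label{generic}
For all $m,r\geq1$, there is a form $h$ of degree $r$ in $m$ variables over $k$ such that
$$\rk(h)\geq\tfrac12(p^m-rW_m).$$
\end{lem}
\begin{proof}
We first note that every ideal $J$ of $A_m$ is generated by at most $W_m$ elements. Indeed, take a minimal Gr\"obner basis of the preimage of $J$ in $k[x_1,\dots,x_m]$. An element with leading monomial $x_i^p$ can be replaced by $x_i^p$, which is zero in $A_m$. The leading monomials of the other elements have all exponents less than $p$ and form an antichain. Hence $\dim J/\mathfrak mJ\leq W_m$. Applying this to $J,\mathfrak mJ,\dots,\mathfrak m^{r-1}J$ gives
\begin{equation}\label{shadow}
\dim\mathfrak m^rJ\geq\dim J-rW_m.
\end{equation}

Now choose $h$ of maximal rank among the forms of degree $r$, and let $J\subset A_m$ be its annihilator. Following \cite{Flanders}, we claim that $h'J\subset hA_m$ for every form $h'$ of degree $r$. Suppose that $u\in J$ and $h'u\notin hA_m$. Let $hu_1,\dots,hu_s$ be a basis of $hA_m$. The vectors $(h+\epsilon h')u_1,\dots,(h+\epsilon h')u_s,h'u$ are independent for $\epsilon=0$, hence also for some $\epsilon\in k^\times$. They all lie in the image of $h+\epsilon h'$, because $(h+\epsilon h')u=\epsilon h'u$. This contradicts the choice of $h$.

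So $\mathfrak m^rJ\subset hA_m$. Since $\dim J=p^m-\rk(h)$, it follows from (\ref{shadow}) that $\rk(h)\geq p^m-\rk(h)-rW_m$.
\end{proof}

\subsection{Forms of large polar index}

\begin{prop}\label{block}
Let $d\geq2$. There is a form $f_0$ of degree $d$ over $\overline{\FF}_p$, in $b$ variables with $1\leq b\leq6d^2$, such that
$$\rho(f_0)\geq\frac{b}{24d^2\log p}.$$
\end{prop}
\begin{proof}
Suppose that $p\leq2d$. We set $m=\lceil16d^2/p^2\rceil\geq4$ and $b=m+1$. Then $b\leq16d^2/p^2+2\leq24d^2/p^2\leq6d^2$. By Lemma \ref{width}, we have $(d-1)W_m\leq p^m/2$. So Lemma \ref{generic} gives a form $h$ of degree $d-1$ in $m$ variables with $\rk(h)\geq p^m/4$. Let $f_0=x_bh(x_1,\dots,x_m)$. Then
$$\rk(f_0)=(p-1)\rk(h)\geq p^b/8.$$
The sine is concave on $[0,\pi/4]$, so $\sin(\frac{\pi}{2p})\geq\sqrt2/p$. Keeping only the term $i=1$ in (\ref{ranks}), we get $p^{-\tau(f_0)}\leq1-1/p^2$. Setting $y_1=\dots=y_m=0$ and $y_b=x_b$ in $f_0^\sharp$ gives back $f_0$. Therefore
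$$\rho(f_0)\geq\tau(f_0)\geq\frac{1}{p^2\log p}\geq\frac{b}{24d^2\log p}.$$

Suppose that $p>2d$. We take $b=1$ and $f_0=x^d$. Since $f_0^\sharp(x,x)=dx^d$ and $p\nmid d$, we have $\rho(f_0)\geq\tau(f_0)$. The operator $x^d$ on $k[x]/(x^p)$ has $d$ Jordan blocks, whose sizes add up to $p$. The sine is concave on $[0,\pi]$, and $s\sin(\pi/s)$ is increasing for $s\geq1$. Hence
$$p^{-\tau(f_0)}\leq\frac{d\sin(\pi/d)}{p\sin(\pi/p)}\leq\frac{d\sin(\pi/d)}{2d\sin(\pi/(2d))}=\cos\Bigl(\frac{\pi}{2d}\Bigr)\leq\exp(-1/d^2).$$
Thus $\rho(f_0)\geq1/(d^2\log p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $r=(n-6Rd^2)/(24d^2\log p)$. We may suppose that $r>0$. By Lemma \ref{tau}(ii), the locus where $\rho(\sum_j\lambda_jf_j)<r$ is closed in $\PP^{R-1}\times\cS_{n,d,R}$. Its projection to $\cS_{n,d,R}$ is closed, and we let $\cU'$ be the complement. It remains to show that $\cU'$ is non-empty.

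Let $f_0$ and $b$ be as in Proposition \ref{block}, and set $s=\lfloor n/b\rfloor$. We take disjoint sets $x^{(1)},\dots,x^{(s)}$ of $b$ variables and distinct elements $c_1,\dots,c_s$ of $\overline{\FF}_p^\times$, and we set
$$f_j=\sum_{i=1}^sc_i^{j-1}f_0(x^{(i)}),\qquad1\leq j\leq R.$$
If $\lambda\neq0$, then $\sum_j\lambda_jc_i^{j-1}$ vanishes for at most $R-1$ indices $i$. By additivity,
$$\rho\Bigl(\sum_j\lambda_jf_j\Bigr)\geq\frac{(s-R+1)b}{24d^2\log p}\geq\frac{n-Rb}{24d^2\log p}\geq r.$$
So $(f_1,\dots,f_R)\in\cU'(\overline{\FF}_p)$.
\end{proof}

\subsection{Rational points on general complete intersections}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\cU$ be the intersection of $\cU'$ with the set of tuples all of whose non-trivial geometric zeros are non-singular. The latter set is open, and it is dense by Bertini's theorem. Since $d\geq2$ and $p\geq2$, we have
$$6Rd^2+48R(R+1)d^3(d+1)\log p\leq(3+144)R^2d^4\log p<n.$$
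So by Theorem \ref{C}, every $\mathbf f\in\cU(K)$ satisfies the assumption of Theorem \ref{B}.

By the Tsen-Lang theorem (see \cite[Chapter 3]{Greenberg}), any $R$ forms of degree $d$ in more than $Rd^2$ variables over $K$ have a non-trivial common zero. After scaling, we see that each $\cO_v^n$ contains a non-singular zero of $\mathbf f$. Let $\Sigma$ be a finite non-empty set of places, and let $x_v\in K_v^n\setminus\{0\}$ be a zero of $\mathbf f$ for each $v\in\Sigma$. We take for $\Omega_v$ a small ball around $x_v$ which does not contain $0$ if $v\in\Sigma$, and $\Omega_v=\cO_v^n$ otherwise. By Theorem \ref{B}, the set $K^n\cap\xi\Omega$ contains a zero of $\mathbf f$ when $|\xi|$ is large. Its class in $X(K)$ is close to the class of $x_v$ for each $v\in\Sigma$. This proves weak approximation.

Now we take $\Omega_v=\cO_v^n$ for all $v$. We set
$$\kappa=n-Rd\geq2,\qquad\delta=\tfrac12\min(\eta,1),\qquad c_0=q^{(n-R)(1-g)}\prod_v\sigma_v>0.$$
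For a divisor $D$, let $N(D)$ be the number of non-zero $x\in\cL(D)^n$ with $\mathbf f(x)=0$. It depends only on the class of $D$. We claim that
\begin{equation}\label{ND}
N(D)=c_0q^{\kappa\deg D}+O(q^{(\kappa-\delta)\deg D})
\end{equation}
for all $D$. For large $\deg D$ this is Theorem \ref{B}. For $\deg D<0$ it holds because $N(D)=0$. Only finitely many classes remain.

Each $x\in K^n\setminus\{0\}$ has a smallest divisor $D_x$ with $x\in\cL(D_x)^n$, and $H(x)=q^{\deg D_x}$. Let $N^*(D)$ be the number of zeros $x$ of $\mathbf f$ with $D_x=D$. Then $N(D)=\sum_{Z\geq0}N^*(D-Z)$. Since $\kappa-\delta>1$, M\"obius inversion and (\ref{ND}) give
$$N^*(D)=\frac{c_0}{\zeta_K(\kappa)}q^{\kappa\deg D}+O(q^{(\kappa-\delta)\deg D}).$$
The number of points of $X(K)$ of height $q^e$ is the sum of $N^*(D)/(q-1)$ over representatives $D$ of the $h_K$ divisor classes of degree $e$. This gives the asymptotic formula, with
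\begin{equation}\label{const}
c=\frac{h_K\,q^{(n-R)(1-g)}}{(q-1)\,\zeta_K(n-Rd)}\prod_v\sigma_v.
\end{equation}
\end{proof}

\section{Examples and Questions}

We give two examples on the scope of Theorem \ref{B}, and then two questions.

\begin{example}
Let $R=1$ and $n_0=\lceil150d^4\log p\rceil$, and let $\cU'\subset\cS_{n_0,d,1}$ be as in Theorem \ref{C}. The polar index does not increase under restriction. So Theorem \ref{B} applies to every form, singular or not, whose restriction to a single subspace of dimension $n_0$ lies in $\cU'$. If $n\geq sn_0$, then the restrictions to $s$ disjoint sets of $n_0$ variables are independent. Thus the forms to which Theorem \ref{B} does not apply lie in a closed subset of $\cS_{n,d,1}$ of codimension at least $s$.
\end{example}

\begin{example}\label{fermat}
The form $f=\sum_ix_i^{p+1}$ defines a smooth hypersurface. However, $f^\sharp=\sum_iy_ix_i^p$ acts by zero on $A_{2n}$, so $\rho(f)=0$ for all $n$. For $q=2$, the polynomial $F=\sum_i(x_i^3+x_i)$ vanishes on $\FF_2^n$, and its exponential sum with $m=1$ equals $1$. So in small characteristic, smoothness of the leading form cannot by itself give a non-trivial bound with constant $1$ as in Theorem \ref{D}.
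\end{example}

\begin{Qu}
Does the conclusion of Theorem \ref{A} hold for every smooth hypersurface of degree $d$ over $\FF_2(t)$, with a number of variables polynomial in $d$?
\end{Qu}

The proof of Proposition \ref{sum} uses that the additive characters of a function field have order $p$. This has no counterpart for Weyl sums over the integers.

\begin{Qu}
Does the Hardy-Littlewood asymptotic formula hold over $\QQ$ for all forms of degree $d$ in a dense Zariski open set, with a number of variables polynomial in $d$?
\end{Qu}

\begin{thebibliography}{99}

\bibitem{Birch} B.~J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.

\bibitem{BP} T.~D. Browning and S.~M. Prendiville, \emph{Improvements in Birch's theorem on forms in many variables}, J. Reine Angew. Math. \textbf{731} (2017), 203--234.

\bibitem{BVY} T.~Browning, P.~Vishe and S.~Yamagishi, \emph{Rational curves on complete intersections and the circle method}, arXiv:2404.11123.

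\bibitem{BTK} N.~G. de Bruijn, C.~van Ebbenhorst Tengbergen and D.~Kruyswijk, \emph{On the set of divisors of a number}, Nieuw Arch. Wiskunde (2) \textbf{23} (1951), 191--193.

\bibitem{CHLLTV} E.~Chattopadhyay, P.~Hatami, C.~H. Lee, S.~Lovett, A.~Tal and E.~Viola, \emph{Exponential correlation bounds for polynomials}, arXiv:2609.28839.

\bibitem{CN} R.~Cluckers and K.~H. Nguyen, \emph{Combining Igusa's conjectures on exponential sums and monodromy with semicontinuity of the minimal exponent}, Algebra Number Theory \textbf{18} (2024).

\bibitem{DW} Y.~Diao and L.~Wurzinger, \emph{Improved bounds in Birch's theorem for forms in many variables}, arXiv:2609.00757.

\bibitem{Flanders} H.~Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962), 10--16.

\bibitem{Greenberg} M.~J. Greenberg, \emph{Lectures on forms in many variables}, W.~A. Benjamin, 1969.

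\bibitem{HM} C.~Han and P.~Monsky, \emph{Some surprising Hilbert-Kunz functions}, Math. Z. \textbf{214} (1993), 119--135.

\bibitem{HL1} M.~Hase-Liu, \emph{A higher genus circle method and an application to geometric Manin's conjecture}, arXiv:2402.10498.

\bibitem{HL2} M.~Hase-Liu, \emph{Birch's theorem over function fields with quadratically many variables}, arXiv:2608.27285.

\bibitem{Igusa} J.~Igusa, \emph{Lectures on forms of higher degree}, Tata Institute of Fundamental Research, 1978.

\bibitem{Lee} S.~A. Lee, \emph{Birch's theorem in function fields}, arXiv:1109.4953.

\bibitem{LW} Y.-R. Liu and T.~D. Wooley, \emph{Waring's problem in function fields}, J. Reine Angew. Math. \textbf{638} (2010), 1--67.

\bibitem{More} \emph{More on correlation bounds for polynomials}, arXiv:2612.35847.

\bibitem{Nguyen} K.~H. Nguyen, \emph{Uniform estimate of Lang-Weil type for counting points of schemes over finite rings}, arXiv:2610.01748.

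\bibitem{Peyre} E.~Peyre, \emph{Points de hauteur born\'ee sur les vari\'et\'es de drapeaux en caract\'eristique finie}, Acta Arith. \textbf{152} (2012), 185--216.

\bibitem{Sawin} W.~Sawin, \emph{The asymptotic in Waring's problem over function fields via a singular locus in the circle method}, arXiv:2412.14053.

\bibitem{Smo} R.~Smolensky, \emph{Algebraic methods in the theory of lower bounds for Boolean circuit complexity}, Proc. 19th ACM Symposium on Theory of Computing (1987), 77--82.

\bibitem{Strassen} V.~Strassen, \emph{The asymptotic spectrum of tensors}, J. Reine Angew. Math. \textbf{384} (1988), 102--152.

\end{thebibliography}

\end{document}
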